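# Approximate convex hulls in linear time and with optimally many queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix the dimension $d$. We give a deterministic algorithm that computes an $\varepsilon$-kernel of optimal size $O(\varepsilon^{-(d-1)/2})$ for $n$ points in $O(n)$ time, with no dependence on $\varepsilon$. In time $O(n+\varepsilon^{-(d-1)/2})$ we also approximate diameter, width and Minkowski sums, and build a structure of size $O(\varepsilon^{-(d-1)/2})$ that answers approximate membership and extreme-point queries in constant time. When the points are accessible only through halfspace emptiness queries, we show that the optimal error after $q$ queries is $\Theta(q^{-2/(d-1)})$ and can be attained in $O(q)$ time.

## 1. Introduction

Throughout, $d\ge2$ is fixed, $0<\varepsilon<1$, and
$$E=\varepsilon^{-(d-1)/2}.$$
For a compact set $K\subset\mathbb R^d$, let $h_K(u)=\max_{x\in K}\langle x,u\rangle$ and $w_K(u)=h_K(u)+h_K(-u)$. An *$\varepsilon$-kernel* of a point set $P$ is a subset $S$ with $w_S\ge(1-\varepsilon)w_P$ in every direction. This is the standard notion of an approximate convex hull. Kernels of size $O(E)$ exist, and this size is optimal in the worst case [1, 8, 14].

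### Previous results

**Range queries.** Schibler, Xue and Zhu [23] ask how well the convex hull of an unknown set $P\subset[0,1]^d$ can be approximated with $q$ range-emptiness queries. They measure error by the volume of the symmetric difference. For deterministic adaptive algorithms, they obtain $\Theta(q^{-1/(d-1)})$ with boxes. With halfspaces they treat $d=2$ and obtain $q^{-2}$ up to logarithmic factors.

In the polar model of membership queries, Cornelissen, Apers and Gribling [13] show that the query complexity is $E$ up to polylogarithmic factors. For functions of one variable, with exact values and derivatives, Rote [22] proved that the sandwich algorithm attains the optimal rate.

**Explicit input.** Agarwal, Har-Peled and Varadarajan [1] compute a kernel of size $O(E)$ in $O(n+E^3)$ time. Chan [9] obtained $O(n+\varepsilon^{-(d-3/2)})$, which settles the plane, and $O((n+\varepsilon^{-(d-2)})\log\frac1\varepsilon)$ for $d\ge3$. He posed the problem of finding a faster algorithm. Improvements followed from Arya and Chan [3] and Chan [10].

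Arya, da Fonseca and Mount [5], noting that no linear-time algorithm was known, obtained $O(n\log\frac1\varepsilon+E\varepsilon^{-\alpha})$ for every fixed $\alpha>0$. The same bound is known for diameter, width, Minkowski sums, and the preprocessing of query structures of size $O(E)$ [5, 6]. These structures answer membership queries in $O(\log\frac1\varepsilon)$ time [4, 5] and directional width queries in $O(\log^2\frac1\varepsilon)$ time [5]. Constant membership query time was known with space $O(E^2)$, using a grid and the floor function [7].

### New results

We use the real RAM with the floor function, as is usual for grid-based geometric algorithms. In Theorems 1 and 2, floor is applied only to numbers of polynomial magnitude, and the algorithms use neither hashing nor randomness.

**Theorem 1.** Let $P$ be a set of $n$ points in $\mathbb R^d$, and let $K=\operatorname{conv}P$.

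**(a)** An $\varepsilon$-kernel of $P$ of size $O(E)$ can be computed in $O(n)$ time.

**(b)** In $O(n+E)$ time one can build a structure of size $O(E)$ that answers the following queries in $O(1)$ worst-case time.

- *Extreme point:* given $u$, return $p\in P$ with $\langle p,u\rangle\ge h_K(u)-\varepsilon w_K(u)$.
- *Membership:* given $x$, answer yes if $x\in K$, and no if $x\notin K+\varepsilon(K-K)$.

The membership result also holds for a polytope given by $n$ halfspaces.

**(c)** Let $L$ be the Minkowski sum of two polytopes, each given by at most $n$ points or halfspaces. In $O(n+E)$ time one can compute a polytope between $L$ and $L+\varepsilon(L-L)$. It can be given by $O(E)$ points or by $O(E)$ halfspaces, as desired.

**(d)** The diameter and the minimum width of $P$ can be approximated within a factor $1+\varepsilon$ in $O(n+E)$ time.

Part (a) is optimal in both time and size. In part (d) the time is linear when $n\ge E$; we claim no lower bound for smaller $n$.

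**Theorem 2.** Let $P\subset[0,1]^d$ be an unknown nonempty finite set. With $q$ adaptive halfspace emptiness queries and $O(q)$ time, a deterministic algorithm finds an intersection of $O(q)$ halfspaces containing $\operatorname{conv}P$ whose Hausdorff error and volume error are both $O(q^{-2/(d-1)})$.

Conversely, every randomized algorithm that asks $q$ yes/no questions of any kind has worst-case expected volume error $\Omega(q^{-2/(d-1)})$.

This closes the planar gap in [23] and settles every higher dimension. It also shows that no other range shape does better than halfspaces. The lower bound is the classical cap argument [13, 14]; the upper bound is the new part.

### Method

There are three steps.

1. A convex function can be tabulated, at optimal size and with constant lookup time, using constant amortized work per entry (Section 4).
2. Given tables for a body and its polar, a batch of extreme-point queries can be answered to higher precision by one radix sort. This lets us refine both tables (Section 6).
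3. The refinements can be scheduled so that each input point is scanned only a constant number of times on average (Section 7).

The cells of our tables are a functional version of Macbeath regions. Their overlap property goes back to Ewald, Larman and Rogers [15], and their use for hierarchies and local kernels is due to [4, 5]. Lemma 5 is an integral counterpart of the volume-sensitive counts of Macbeath regions in [2]. We prove it with the logarithmic Laplace transform, as used by Klartag [18]. The two recursive calls in Section 7 follow the sample-and-filter pattern of [12, 16].

## 2. Conventions

Put $m=d-1$ and $B=[-1,1]^m$. Let $D$ be the Euclidean unit ball of $\mathbb R^d$. The norm $\|\cdot\|$ is the maximum norm. For a set, $|\cdot|$ denotes volume or cardinality, and $K^\circ$ denotes the polar of $K$.

A *scale* is a number $t=4^{-j}$ with $j\ge0$ an integer. We write
$$\delta=\sqrt t,\qquad N=N(t)=t^{-m/2}.$$

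A *box* is a set $X=x+R$ with $R=AB$ for an invertible matrix $A$. Its double is $2X=x+2R$. Its *$k$-subdivision* consists of the $k^m$ translates of $R/k$ that tile it, called *pieces*. The piece containing a given point is found in $O(1)$ time using floor.

Hidden constants depend only on $d$ and on the Lipschitz or roundness constants introduced below. In the applications these also depend only on $d$. We make no attempt to optimize them.

We use linear-time selection and the following standard facts.

- For convex bodies in $\mathbb R^m$, $|U-U|\le4^m|U|$ [21]. If $M=-M$, then $|M||M^\circ|=\Omega(1)$, by John's theorem.
- Linear programming in fixed dimension takes deterministic linear time [20].
- For fixed $r$ and any $n$ points in $\mathbb R^d$, one can find in deterministic $O(n)$ time a *$(1/r)$-net*: a subset of size $O(1)$ that meets every open halfspace containing more than $n/r$ of the points [11, 19].

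We also use a standard greedy choice of basis.

**Lemma 3.** Let $W\subset\mathbb R^k$ be compact and spanning. For $j=1,\dots,k$, choose a nonzero linear form $\phi_j$ vanishing on $w_1,\dots,w_{j-1}$, and choose $w_j\in W$ maximizing $|\phi_j|$. Then every $w\in W$ equals $\sum c_jw_j$ with $|c_j|\le2^k$.

*Proof.* Since $\phi_j(w_j)\neq0$, the $w_j$ form a basis. Applying $\phi_j$ to $w$ gives $|c_j|\le1+\sum_{i>j}|c_i|$. ∎

## 3. Estimates for convex functions

Let $f:\mathbb R^m\to\mathbb R$ be convex with Lipschitz constant $O(1)$, and fix a scale $t$. For $s>0$ define
$$\Delta_x(w)=f(x+w)+f(x-w)-2f(x),\qquad M(x,s)=\{w\in\delta B:\Delta_x(w)\le s\}.$$
The function $\Delta_x$ is even and convex, and vanishes at $0$. Hence $M(x,s)$ is an origin-symmetric convex body, and
$$M(x,s)\subseteq M(x,\rho s)\subseteq\rho M(x,s)\qquad(\rho\ge1).\tag{1}$$

**Lemma 4.**

(a) If an affine function $a$ supports $f$ at $x$, then $0\le f-a\le s$ on $x+M(x,s)$.

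(b) If $y\in x+\frac18M(x,s)$, then $\frac14M(x,s)\subseteq M(y,s)\subseteq4M(x,s)$.

*Proof.* The values of $f-a$ at $x\pm w$ are nonnegative and sum to $\Delta_x(w)$. This proves (a).

If $y-x$ and $w$ both lie in $\frac12M(x,s)$, then (a) gives $\Delta_y(w)\le2s$, so $\Delta_y(w/2)\le s$. Thus $y-x\in\frac12M(x,s)$ implies $\frac14M(x,s)\subseteq M(y,s)$. Under the hypothesis of (b), this gives $x-y\in\frac12M(y,s)$, so we can also apply the implication with $x$ and $y$ exchanged. ∎

The next inequality controls the total cost of all thin regions at once.

**Lemma 5.** $\displaystyle\int_{2B}|M(x,t)|^{-2}\,dx=O(t^{-m})$.

*Proof.* Let $F(x)=f(x)+C\sqrt{1+\langle x,x\rangle}$. Choose the constant $C$ so that the second difference of the added term is at least $2\|w\|^2$ for $x\in2B$ and $w\in B$. For $x\in2B$, set
$$M_x=\{w:F(x+w)+F(x-w)-2F(x)\le t\}.$$
This convex set contains $0$ and no vector of norm $\delta$. Hence $M_x\subseteq M(x,t)$.

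Since $F$ is Lipschitz, its Legendre transform $F^*$ has a domain $\Omega$ of volume $O(1)$. Put
$$e_x(u)=F(x)+F^*(u)-\langle x,u\rangle\ge0,\qquad U_x=\{u:e_x(u)\le t\}.$$
The set $U_x$ is compact and convex. We claim that
$$U_x-U_x\supseteq\tfrac t2M_x^\circ.\tag{2}$$

Take $u_0\in\partial F(x)$, and let $G(z)=F(x+z)-F(x)-\langle u_0,z\rangle\ge0$. For $w\in\partial M_x$ we have $G(w)+G(-w)=t$. After changing the sign of $w$ if necessary, $G(w)\ge t/2$. Then $G(rw)+t/2\ge rt/2$ for every real $r$.

By the Hahn–Banach theorem, there is $v$ with $\langle v,w\rangle=t/2$ and $\langle v,\cdot\rangle\le G+t/2$ everywhere. The latter inequality says that $u_0+v\in U_x$. Also $u_0\in U_x$. So the support function of $U_x-U_x$ is at least $t/2$ on $\partial M_x$, where the support function of $M_x^\circ$ equals $1$. This proves (2). The volume facts in Section 2 now give
$$|U_x|=\Omega\big(t^m/|M(x,t)|\big).\tag{3}$$

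Consider the probability density on $\Omega$ proportional to $\exp(-e_x(u)/t)$, and let $\Sigma_x$ be its covariance matrix. The density is at most $e/|U_x|$. By Markov's inequality, an ellipsoid of volume $O(\sqrt{\det\Sigma_x})$ carries half its mass. Therefore
$$\det\Sigma_x=\Omega(|U_x|^2).\tag{4}$$

Finally, let
$$\varphi(x)=t\log\int_\Omega\exp\big((\langle x,u\rangle-F^*(u))/t\big)\,du.$$
Its gradient is the mean of the above density, and so lies in $\overline\Omega$. Its Hessian is $\Sigma_x/t$, which is positive definite. Thus $\nabla\varphi$ is injective, and a change of variables gives
$$\int_{2B}\det(\Sigma_x/t)\,dx\le|\Omega|=O(1).$$
Combine this with (3) and (4). ∎

Let $\mathcal Q_t$ be the tiling of $B$ by cubes $Q=x_Q+\frac{\delta}{16m}B$. It has $O(N)$ cubes. Put $\omega_Q=\max_j\Delta_{x_Q}(\delta\mathbf e_j)$, where the $\mathbf e_j$ are the coordinate vectors.

**Lemma 6.** We have $\sum_Q\omega_Q=O(tN)$. If $a$ supports $f$ at $x_Q$, then $f-a\le\omega_Q$ on $Q$.

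*Proof.* For each $j$, the centers split into $O(\delta^{1-m})$ progressions with step $\delta\mathbf e_j$. Along each progression, the sum of $\Delta_{x_Q}(\delta\mathbf e_j)$ telescopes to $O(\delta)$, because $f$ is Lipschitz. The total is $O(\delta^{2-m})=O(tN)$.

For the second statement, $f-a\le\omega_Q$ at the points $x_Q\pm\delta\mathbf e_j$, and their convex hull contains $Q$. ∎

## 4. Tabulating a convex function

A *$t$-table for $f$* is a family of boxes $X=x+R$, called *cells*, together with affine functions $\ell_X$. The cells cover $B$, their doubles lie in $2B$, and the following hold.

- **(T1)** $f\le\ell_X\le f+C_0t$ on $2X$, where $C_0=34+72m$.
- **(T2)** Every cell has $R\subseteq\delta B$, every point lies in $O(1)$ cells, and $\sum_X1/|X|=O(t^{-m})$.
- **(T3)** A structure of size $O(N)$ *locates* any point of $B$ in $O(1)$ time, returning one cell that contains it.

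Since $|X|\le(2\delta)^m$, (T2) implies that there are $O(N)$ cells. Every table in this paper is produced by the next theorem, so the constants in (T1)–(T3) do not grow under iteration.

**Theorem 7.** Given an oracle $\tilde f$ with $|\tilde f-f|\le t$ on $3B$, one can construct a $t$-table for $f$ with $O(N)$ oracle calls and $O(N)$ further time.

*Proof.* Let $\tilde\Delta$ denote second differences of $\tilde f$, so that $|\tilde\Delta-\Delta|\le4t$. We build a tree of depth $2m$ for each $Q\in\mathcal Q_t$. The leaves will be the cells.

Let $\rho=\rho_Q$ be the least positive integer with
$$8t\rho^{2m}\ge\max_j\tilde\Delta_{x_Q}(\delta\mathbf e_j)+4t.$$
It can be found in $O(\rho)$ time. By Lemma 6,
$$\sum_Q\rho_Q^{2m}=O(N).\tag{5}$$
For $0\le i\le2m$, set
$$s_i=8t\rho^{2m-i},\qquad\gamma_i=\frac{8^{-i}}{16},\qquad c=\frac{\gamma_{2m}}{2^{m+3}m}.$$
Each node at depth $i$ will be a box $x+R$ satisfying
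$$cM(x,s_i)\subseteq R\subseteq\gamma_iM(x,s_i).\tag{6}$$
The root is $Q$. It satisfies (6) because $s_0\ge\omega_Q$, and so $\frac\delta mB\subseteq M(x_Q,s_0)\subseteq\delta B$.

**The shape of a child.** Let $x+R$, with $R=AB$, be a node at depth $i<2m$. For a point $y$ in this box, put $M'=M(y,s_{i+1})$. By (1), (6) and Lemma 4,
$$\tfrac4\rho R\subseteq M'\subseteq\tfrac4cR.\tag{7}$$
Using $O(\rho^m)$ time and oracle calls, compute
$$W=\{w\in\rho^{-1}A\mathbb Z^m\cap\tfrac4cR\cap\delta B:\tilde\Delta_y(w)\le s_{i+1}\}.$$
Since $4t\le s_{i+1}/2$, we have $W\subseteq\frac32M'$, and $W$ contains every lattice point of $\frac12M'$.

Every vector differs from a lattice point by an element of $\frac1{2\rho}R\subseteq\frac18M'$. Hence $\frac38M'\subseteq W+\frac18M'$. Comparing support functions gives $\frac14M'\subseteq\operatorname{conv}W$.

Apply Lemma 3 to $W$, and let $A'$ have the resulting basis as its columns. Then $A'B\subseteq2mM'$ and $M'\subseteq2^{m+2}A'B$. Therefore
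$$R_y=\frac{\gamma_{i+1}}{2m}A'B$$
satisfies $cM'\subseteq R_y\subseteq\gamma_{i+1}M'$, as (6) requires.

**Choosing the children.** Scan the pieces of the $(\rho/c)$-subdivision of $x+R$. When a piece with center $y$ is still unassigned, create the child $y+R_y$. Assign to this child every unassigned piece whose center lies in $y+\frac12R_y$.

By (7), $\frac c\rho R\subseteq\frac14R_y$, so each piece lies in the child to which it is assigned. Store the assignments in an array. The time, space and number of oracle calls are $O(\rho^m)$ per node of the tree. A point is located by finding its root and making $2m$ array lookups.

**Bounded overlap.** Define the *halo* of a depth-$i$ node to be $x+2\gamma_iM(x,s_i)$. It contains the double of the node. A child's halo lies in its parent's halo, because $M(y,s_{i+1})\subseteq4M(x,s_i)$ and $\gamma_i+8\gamma_{i+1}=2\gamma_i$. Root halos lie in $2B$ and have bounded overlap. In particular, all oracle calls are made in $3B$.

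Suppose $z$ lies in the halos of several children of one node, and put $M_z=M(z,s_{i+1})$. By Lemma 4(b), each of their centers $y$ satisfies
$$y\in z+\tfrac12M_z,\qquad\tfrac12R_y\supseteq\tfrac c8M_z.$$
By the greedy rule, the difference of two such centers lies outside $\frac c8M_z$. A volume packing argument shows that there are $O(1)$ of them. Since halos are nested and the depth is constant, every point lies in $O(1)$ halos in the entire forest.

**Total cost.** For a point $z$ in a node $X=x+R$ of depth $i$, we have $M(z,t)\subseteq M(z,s_i)\subseteq\frac4cR$. Hence
$$\frac1{|X|}=O\Big(\int_X|M(z,t)|^{-2}dz\Big).$$
Bounded overlap and Lemma 5 give
$$\sum_{\text{all nodes }X}\frac1{|X|}=O(t^{-m}).\tag{8}$$
This proves (T2).

Let $\nu_Q$ be the number of nodes in the tree of $Q$. These nodes lie in the root's halo and have bounded overlap, so their volumes sum to $O(\delta^m)$. By Cauchy–Schwarz,
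$$\nu_Q^2\le O(\delta^m)\sum_{X\text{ in the tree of }Q}\frac1{|X|}.$$
Thus (8) gives $\sum_Q\nu_Q^2=O(N)$. By (5) and Cauchy–Schwarz again, the total cost is
$$O\Big(\sum_Q\nu_Q\rho_Q^m\Big)=O(N).$$
This proves (T3) and the claimed bounds.

**The affine functions.** Let $X=x+AB$ be a leaf, and let $a$ support $f$ at $x$. By Lemma 4(a), $0\le f-a\le8t$ on $2X$. Let $\ell$ be the affine function interpolating $\tilde f$ at $x$ and at the points $x+A\mathbf e_j$. At these points $|\ell-a|\le9t$. Hence on $2X$ we have $|\ell-a|\le(9+36m)t$ and $|\ell-f|\le(17+36m)t$. Take $\ell_X=\ell+(17+36m)t$. ∎

### Tables for convex sets

Let $K\subset\mathbb R^d$ be compact and convex, and contained in a ball of radius $O(1)$ about the origin. A *$t$-table for $K$* consists of $t$-tables for the restrictions of $h_K$ to the $2d$ hyperplanes $\{u_i=\pm1\}$. We extend each $\ell_X$ to a linear function on $\mathbb R^d$.

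To locate $u\ne0$, we locate $\hat u=u/\|u\|$, breaking ties between hyperplanes by a fixed rule. The resulting cell $X$ satisfies
$$h_K(u)\le\ell_X(u)\le h_K(u)+C_0t\|u\|.\tag{9}$$
So a table is itself a constant-time oracle. By Theorem 7, it can be *coarsened* to any scale $s\ge3C_0t$ in $O(N(s))$ time.

A table also yields a polytope defined by $O(N)$ halfspaces:
$$K^+=\{x:\langle x,v\rangle\le\ell_X(v)\text{ for every cell }X\text{ and vertex }v\text{ of }X\}.$$
By (T1), $K\subseteq K^+$. By convexity, $h_{K^+}\le\ell_X$ on each cell $X$. Hence
$$K\subseteq K^+\subseteq K+C_0tD.\tag{10}$$

## 5. Proof of Theorem 2

**Upper bound.** Let $K=\operatorname{conv}P$. A halfspace emptiness query compares $h_K(u)$ with a number of our choice. For $\|u\|\le3$, a constant number of queries determines $h_K(u)$ within $1$. Theorem 7 therefore gives a $1$-table.

Suppose we have a $4t$-table. By (9), it confines $h_K(u)$ to an interval of length $O(t)$ whenever $\|u\|\le3$. A binary search with $O(1)$ queries reduces the error to $t$. Theorem 7 now produces a $t$-table with $O(N(t))$ queries and time.

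The costs form a geometric series, so $q$ queries reach a scale $t=O(q^{-2/m})$. Output $K^+\cap[0,1]^d$. By (10) and Steiner's formula, both errors are $O(t)$. If $q$ is too small to build the first table, output the cube.

**Lower bound.** After rescaling, we may work inside $D$. For small $\tau$, choose a set $V$ of $\Theta(\tau^{-m/2})$ unit vectors at pairwise Euclidean distance at least $3\sqrt\tau$. The caps
$$C_z=\{x\in D:\langle x,z\rangle>1-\tau\},\qquad z\in V,$$
are disjoint. Fix a finite set $W$ with $(1-2\tau)D\subseteq\operatorname{conv}W\subseteq(1-\tau)D$. Let $P=W\cup V'$, where $V'$ is a uniformly random subset of $V$.

Put $G_z=C_z\cap\operatorname{conv}(\{z\}\cup(1-2\tau)D)$. This set contains a cone of height $\tau$ and radius $\Omega(\sqrt\tau)$, so its volume is $\Omega(\tau^{1+m/2})$. The hull of $P$ contains $G_z$ if $z\in V'$, and misses it otherwise.

From an algorithm's output, guess that $z\in V'$ exactly when the output covers at least half of $G_z$. Each wrong guess contributes at least $|G_z|/2$ to the error.

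A deterministic algorithm has at most $2^q$ possible outputs. By Hoeffding's inequality, the probability that any of them gives fewer than $|V|/4$ wrong guesses is at most $2^qe^{-|V|/8}$. Choose $\tau=\Theta(q^{-2/m})$ with $|V|\ge8(q+1)$. This probability is then below $1/2$, so the expected error is $\Omega(\tau)$. Averaging over the random bits extends the bound to randomized algorithms. ∎

## 6. Refining a body and its polar

Fix a constant $\kappa\geq 1$. Call a convex body $K$ *round* if $\kappa^{-1}D\subseteq K\subseteq\kappa D$. Then $K^\circ$ is also round, and $K=\{x:h_{K^\circ}(x)\le1\}$. In this section $K$ is round, so every statement also applies with $K$ and $K^\circ$ exchanged.

An *$\alpha$-core* of $K$ is a finite set $S\subset K\setminus\{0\}$ with $h_S\ge(1-\alpha)h_K$.

A $t$-table for $K^\circ$ yields a core of $K$ with $O(N)$ points:
$$I=\{v/\ell_X(v):v\text{ a vertex of a cell }X\}\quad\text{is a }\kappa C_0t\text{-core of }K.\tag{11}$$
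Indeed, the polar of $I$ is $(K^\circ)^+$, which by (10) lies between $K^\circ$ and $(1+\kappa C_0t)K^\circ$.

**Lemma 8.** Let $X$ be a cell of a $t$-table for $K$, and let $p\in K$. If $\langle p,v\rangle\ge h_K(v)-bt$ for some $v\in X$, then
$$0\le\ell_X-\langle p,\cdot\rangle\le4(C_0+b)t\quad\text{on }2X.$$

*Proof.* The affine function $\psi=\ell_X-\langle p,\cdot\rangle$ is nonnegative on $2X$. Let $x$ be the center of $X$. By central symmetry, $\psi\le2\psi(x)$ on $2X$ and $\psi\ge\psi(x)/2$ on $X$. Finally, $\psi(v)\le(C_0+b)t$. ∎

**Lemma 9 (sieve).** Suppose we are given a $t$-table for $K^\circ$, a finite set $S\subset K\setminus\{0\}$, and an integer $k\ge1$. Let $\sigma$ be the number of cells in which points of $S$ are located. In $O(|S|+\sigma k^m)$ time we can find $S'\subseteq S$, with at most $k^m$ points located in each cell, that has the following property.

Whenever $p\in S$, $h_K(u)=1$ and $\langle p,u\rangle\ge1-t$, some $p'\in S'$ satisfies
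$$\langle p',u\rangle\ge\langle p,u\rangle-O(t/k).$$
The constants are independent of $k$.

*Proof.* Locate each $\hat p$ in a cell $X$, and then in a piece of the $k$-subdivision of $X$. In each piece, keep a point maximizing $\ell_X(p)$. Allocate an array only for the cells that are reached. This gives the time bound.

Let $p$ and $u$ be as stated, and let $p'$ be the point kept in the piece of $p$. We have $u\in K^\circ$ and $\langle p,u\rangle\ge(1-t)h_{K^\circ}(p)$. By homogeneity, $\langle\hat p,u\rangle\ge h_{K^\circ}(\hat p)-O(t)$. Lemma 8, applied to $K^\circ$, shows that $\psi=\ell_X-\langle\cdot,u\rangle$ lies in $[0,O(t)]$ on $X$.

On $X$, the function $\ell_X$ lies between two positive constants. The oscillation of an affine function on a piece is $1/k$ times its oscillation on $X$. Hence $\theta=\psi/\ell_X$ varies by $O(t/k)$ on a piece.

For $z\in\{p,p'\}$ we have $\langle z,u\rangle=(1-\theta(\hat z))\ell_X(z)$. Moreover, $1-\theta(\hat p)\ge0$ and $\ell_X(p)\le\ell_X(p')=O(1)$. Therefore
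$$\langle p',u\rangle\ge(1-\theta(\hat p))\ell_X(p')-O(t/k)\ge\langle p,u\rangle-O(t/k).\qquad∎$$

Fix a sufficiently large constant $\beta$, depending only on $d$ and $\kappa$. For a cell $X$ of a $t$-table for a round body, define
$$Z_X=\{z\in\mathbb R^d:|\ell_X-\langle z,\cdot\rangle|\le\beta t\text{ on }X\}.$$

**Lemma 10.** Fix an integer $k\geq 1$, and consider the grid of side $\delta/k$ in $\mathbb R^d$. In $O_k(\delta^m/|X|)$ time we can list $O_k(\delta^m/|X|)$ grid cubes, including all those that meet $Z_X$. Over all cells of the table, the lists have total length $O_k(N)$. The listed cubes have integer indices of magnitude $O_k(N)$.

*Proof.* By symmetry, assume $X=(x+AB)\times\{1\}$. Identify $\ell_X$ with a vector, and write $z-\ell_X=(y,y_d)$. If $z\in Z_X$, then
$$y\in T:=\{y:\|A^{\mathsf T}y\|\le\beta t\},\qquad|\langle y,x\rangle+y_d|\le\beta t.$$
The box $T$ has volume $O(t^m/|X|)$. Since $AB\subseteq\delta B$, it contains $(\beta\delta/m)B$. Thus $T+\delta B$ lies in a constant dilate of $T$. It follows that any translate of $T$ meets $O_k(|T|/\delta^m)=O_k(\delta^m/|X|)$ cubes of the $m$-dimensional grid.

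List these cubes by a graph search from the center. Above each, the second inequality confines the last coordinate to an interval of length $O(\delta)$, which accounts for $O_k(1)$ cubes in $\mathbb R^d$.

By (T2), the total length is $O_k(\delta^mt^{-m})=O_k(N)$. Each list spans $O_k(N)$ indices in each coordinate, and $Z_X$ contains a point of the body by Lemma 8. Since $1/\delta\le N$, the bound on the indices follows. ∎

The next proposition is the central step. It uses tables of precision $t$ to answer queries to a much finer precision.

**Proposition 11.** There are constants $C_1,\eta_1>0$ such that the following holds for every fixed $\eta\in(0,\eta_1]$. Suppose we are given $t$-tables for $K$ and $K^\circ$, and an $\eta t$-core $S$ of $K$. In $O_\eta(|S|+N)$ time we can build a structure of size $O_\eta(N)$ which, given $u$, returns in $O(1)$ time a point $p\in S$ with
$$\langle p,u\rangle\ge(1-C_1\eta t)h_K(u).$$

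*Proof.* The constants in all error estimates below are independent of $\eta$. Put $k=\lceil1/\eta\rceil$ and apply Lemma 9. The resulting set $S'$ is an $O(\eta t)$-core. If $\eta_1$ is small enough, it is also a $t$-core.

For each cell $Y$ of the table for $K$, take the centers $v$ of the pieces of its $k$-subdivision. We first find a nearly extreme point for every such $v$. Put $u_v=v/\ell_Y(v)$, so that $1-O(t)\le h_K(u_v)\le1$.

Let $[z]$ be the cube containing $z$ in the grid of side $\delta/k$. We create two kinds of records, keyed by ordered pairs of cubes.

- A point $p\in S'$, located in a cell $X$ of the table for $K^\circ$, makes an *offer* with key $([p],b)$ for every cube $b$ listed for $Z_X$.
- A center $v$ belonging to $Y$ makes a *request* with key $(a,[u_v])$ for every cube $a$ listed for $Z_Y$.

Each cell contributes at most $k^m$ points or centers. By Lemma 10, there are $O_\eta(N)$ records, and they can be generated and radix sorted in $O_\eta(N)$ time.

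Among the offers with key $(a,b)$, declare as *winner* a point maximizing $\langle p,z_b\rangle$, where $z_b$ is the center of $b$. For each $v$, let $p_v$ maximize $\langle\cdot,v\rangle$ among the winners of the keys it requested.

To analyze $p_v$, write $u=u_v$. Let $p$ maximize $\langle\cdot,v\rangle$ over $S'$, and let $X$ be its cell. Since $S'$ is a $t$-core, $\langle p,v\rangle\ge h_K(v)-O(t)$. Lemma 8 gives $p\in Z_Y$. We also have
$$\langle p,u\rangle\ge(1-t)h_K(u)\ge(1-t)h_K(u)h_{K^\circ}(p).$$
Dividing by $\|p\|$ gives $\langle\hat p,u\rangle\ge h_{K^\circ}(\hat p)-O(t)$. Lemma 8 for $K^\circ$ gives $u\in Z_X$. These two applications determine how large $\beta$ must be.

Thus the key $([p],[u])$ is both offered by $p$ and requested by $v$. Let $p'$ be its winner, and let $b=[u]$. Since $\langle p'-p,z_b\rangle\ge0$,
$$\langle p'-p,u\rangle\ge\langle p'-p,u-z_b\rangle\ge-d(\delta/k)^2\ge-d\eta t.$$
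Consequently,
$$\langle p_v,v\rangle\ge h_K(v)-O(\eta t).\tag{12}$$

Store $p_v$ with the piece centered at $v$. Given a query $u\ne0$, locate $\hat u$ in a cell $Y=y+R$ and in a piece with center $v$, and return $p_v$.

The function $\chi=h_K-\langle p_v,\cdot\rangle$ is convex and nonnegative. By (12) and Lemma 8, it is $O(t)$ on $2Y$. Write $\hat u=v+w/k$ with $w\in R$. Since $v+w\in2Y$,
$$\chi(\hat u)\le\chi(v)+\chi(v+w)/k=O(\eta t).$$
As $h_K(\hat u)\ge1/\kappa$, the result follows by homogeneity. ∎

**Proposition 12 (refinement).** There is a constant $\eta_0\in(0,1)$ with the following property. Given $t$-tables for $K$ and $K^\circ$ and an $\eta_0t$-core $S$ of either body, we can compute $(t/4)$-tables for both bodies in $O(|S|+N(t))$ time.

*Proof.* Assume $S$ is a core of $K$. Proposition 11 gives a constant-time oracle for $h_K$ with error $O(\eta_0t)$ on $\{\|u\|\le3\}$. Use Theorem 7 to build a table for $K$ at a scale $\Theta(\eta_0t)$. By (11), this table yields an $O(\eta_0t)$-core of $K^\circ$ with $O_{\eta_0}(N(t))$ points.

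Apply Proposition 11 to $K^\circ$, using this core and the original two tables. We obtain a constant-time oracle for $h_{K^\circ}$ with error $O(\eta_0t)$.

The constants in these error bounds do not depend on $\eta_0$. Choose $\eta_0$ so small that both applications of Proposition 11 are valid and both oracle errors are at most $t/4$. Then apply Theorem 7 to both oracles. ∎

**Corollary 13 (polarity).** For $t$ below a suitable constant, a $t$-table for $K$ can be converted in $O(N(t))$ time into a table for $K^\circ$ at a scale $\Theta(t)$.

*Proof.* Let $C$ be a large constant. For every scale $s\ge Ct$, coarsening and (11) give an $\eta_0s$-core of $K^\circ$ in $O(N(s))$ time. In the same way we get a constant-size core accurate enough to evaluate $h_{K^\circ}$ within $1$ on $\{\|u\|\le3\}$. So we can build $1$-tables for both bodies. Apply Proposition 12 for $s=1,\frac14,\dots$ while $s\ge Ct$. The costs form a geometric series. ∎

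## 7. Building the tables in linear time

Applying Proposition 12 to the entire input at every scale would take $O(n\log\frac1t+N(t))$ time. We now remove the logarithm.

Fix a constant-size set $P_0$ of nonzero points whose hull is round. We consider finite sets $P$ with $P_0\subseteq P\subset\kappa D\setminus\{0\}$. All their hulls are round.

**Proposition 14.** There is a constant $\Lambda$ such that, if $|P|\le\Lambda N(t)$, then $t$-tables for $K=\operatorname{conv}P$ and $K^\circ$ can be computed in $O(N(t))$ time.

*Proof.* We can evaluate $h_K$ exactly by scanning $P$, and $h_{K^\circ}$ by linear programming. So Theorem 7 gives tables at any constant scale in $O(|P|)$ time. This handles $t\ge1/4$. Assume now that $t\le1/16$, and put $r=2\cdot4^m$. Then $N(16t)=2N/r$.

**Step 1: a sample.** Tile each facet of $[-1,1]^d$ by a copy of $\mathcal Q_t$. Partition $P$ into *buckets* $P_Q$ according to the cube containing $\hat p$. Let $S_1$ be the union of $P_0$ and a $(1/r)$-net of each bucket.

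We have $|S_1|=O(N)$, with a constant independent of $\Lambda$. Fix $\Lambda$ so that $|S_1|\le\Lambda N/r$. Recursively compute $16t$-tables for $K_1=\operatorname{conv}S_1$ and its polar.

**Step 2: outliers.** Let $g=h_{K_1^\circ}$. For each $p\in P$, use (9) to compute a value $\bar g(p)$ with
$$g(p)\le\bar g(p)\le g(p)+O(t).$$
In each bucket, call the $\lfloor|P_Q|/r\rfloor$ points with the largest values *outliers*. Let $P'_Q$ consist of the other points. Let $\xi_Q$ be the least nonnegative number such that $\bar g\le1+\xi_Q$ on $P'_Q$. We claim that
$$\sum_Q\xi_Q=O(tN).\tag{13}$$

Choose $u_Q\in K_1^\circ$ with $\langle x_Q,u_Q\rangle=g(x_Q)$. Apply Lemma 6 to the restriction of $g$ to the hyperplane of $Q$. It gives $g\le\langle\cdot,u_Q\rangle+\omega_Q$ on $Q$.

The open halfspace $\{\langle\cdot,u_Q\rangle>1\}$ misses $S_1$, so it contains at most $|P_Q|/r$ points of $P_Q$. Every other $p\in P_Q$ satisfies
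$$\bar g(p)\le\langle p,u_Q\rangle+\|p\|\omega_Q+O(t)\le1+O(\omega_Q+t).$$
Hence $\xi_Q=O(\omega_Q+t)$, and Lemma 6 proves (13).

Let $S_2$ consist of $S_1$ and all outliers. Then $|S_2|\le2\Lambda N/r=\Lambda N(16t)$. Recursively compute $16t$-tables for $K_2=\operatorname{conv}S_2$ and its polar.

For every scale $s\ge t$, we can now produce an $(\eta_0s/2)$-core $I_s$ of $K_2$, of size $O(N(s))$, in $O(N(s))$ time. If $s/t$ exceeds a suitable constant, coarsen the table for $K_2^\circ$ and use (11). Otherwise take $I_s=S_2$.

**Step 3: refinement.** Write $t_j=4^jt$, and let $t_J=1$. Start with $1$-tables for $K$ and $K^\circ$. In stage $j=J,\dots,1$, we turn $t_j$-tables into $t_{j-1}$-tables.

Let $a_Q$ be the largest $j\in\{1,\dots,J\}$ with $\xi_Q>\eta_0t_j/2$, or $0$ if there is none. By (13),
$$\sum_Q4^{a_Q}=O(N).\tag{14}$$
In particular, all the $a_Q$ can be found in $O(N)$ time.

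Call bucket $Q$ *active* in stages $j\le a_Q$. For $a_Q\ge1$, put
$$b_Q=\Big\lceil\frac{a_Q}{4m}\Big\rceil,\qquad k_Q=C_2\,4^{b_Q},$$
where $C_2$ is a large integer constant.

At the start of stages $a_Q,\ a_Q-b_Q,\ a_Q-2b_Q,\dots$, apply Lemma 9 to $P'_Q$, using the current table for $K^\circ$ and the parameter $k_Q$. The output points serve as the bucket's *proxies* until it is next sieved. Each bucket is sieved at most $4m$ times.

In stage $j$, apply Proposition 12 to the set
$$S^{(j)}=I_{t_j}\cup\{\text{current proxies of all active buckets}\}.$$

**Correctness.** We must show that $S^{(j)}$ is an $\eta_0t_j$-core of $K$. Let $h_K(u)=1$, and choose $p\in P$ with $\langle p,u\rangle=1$.

If $p$ is an outlier, then $h_{K_2}(u)=1$. If $p\in P'_Q$ and $Q$ is inactive, then $p/(1+\xi_Q)\in K_1\subseteq K_2$, so $h_{K_2}(u)\ge1-\eta_0t_j/2$. In both cases,
$$h_{I_{t_j}}(u)\ge(1-\eta_0t_j/2)^2\ge1-\eta_0t_j.$$

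Otherwise, $p\in P'_Q$ for an active bucket. That bucket was last sieved in a stage $j'$ with $j\le j'<j+b_Q$. By Lemma 9, one of its proxies $p'$ satisfies
$$\langle p',u\rangle\ge1-O(t_{j'}/k_Q)\ge1-O(t_j/C_2)\ge1-\eta_0t_j,$$
provided $C_2$ is large enough.

**Running time.** The sets $I_{t_j}$ and the terms $N(t_j)$ in Proposition 12 cost $O(N)$ in total. Scanning the sets $P'_Q$ costs $O(|P|)$. It remains to pay for the sieve arrays and the proxies.

Let $\sigma_Q(j)$ be the number of cells of the $t_j$-table for $K^\circ$, in the hyperplane of $Q$, that meet $Q$. We claim that, for each $j$,
$$\sum_Q\sigma_Q(j)^2=O(N).\tag{15}$$

Take the $2^j$-subdivision of every cell of that table. By (T2), the pieces $Y$ have diameter $O(\delta)$ and bounded overlap, and
$$\sum_Y\frac1{|Y|}=4^{jm}\,O(t_j^{-m})=O(t^{-m}).$$
The pieces meeting $Q$ have total volume $O(\delta^m)$. By Cauchy–Schwarz,
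$$\sigma_Q(j)^2\le O(\delta^m)\sum_{Y\cap Q\ne\emptyset}\frac1{|Y|}.$$
Each piece meets $O(1)$ cubes $Q$, so summing proves (15).

A sieve in stage $j$ creates at most $\sigma_Q(j)k_Q^m$ array entries and proxies. Each proxy is used in at most $b_Q$ stages. Also,
$$b_Qk_Q^m=O(a_Q4^{a_Q/4})=O(4^{a_Q/3}).$$
So the cost attributable to sieves in stage $j$ is at most a constant times
$$\sum_{Q:\,a_Q\ge j}\sigma_Q(j)4^{a_Q/3}
\le\Big(\sum_Q\sigma_Q(j)^2\Big)^{1/2}\Big(4^{-j/3}\sum_Q4^{a_Q}\Big)^{1/2}
=O(4^{-j/6}N),$$
by (14) and (15). The sum over $j$ is $O(N)$.

The total time therefore satisfies
$$T(t)\le2T(16t)+O(N(t)).$$
Since $N(16t)\le N(t)/4$, we conclude that $T(t)=O(N(t))$. ∎

## 8. Proof of Theorem 1

**Normalization.** Choose $p_0\in K$ and apply Lemma 3 to $K-p_0$. This needs $O(1)$ linear optimizations, so it takes $O(n)$ time whether $K$ is given by points or by halfspaces. If $K$ is not full-dimensional, the procedure finds a hyperplane containing it, and we continue in that hyperplane. Dimensions $0$ and $1$ are trivial.

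Otherwise, in the resulting affine coordinates, $K$ contains the standard simplex and lies in $[-2^d,2^d]^d$. Move the centroid of the simplex to the origin. Now $K$ is round, with a constant depending only on $d$.

For point input, discard the origin if it is present. Add the vertices $P_0$ of a small fixed cross-polytope inside $K$, enlarging $\kappa$ as necessary. For halfspace input, $K^\circ$ is the hull of at most $n$ explicit points, and we treat it in the same way.

Let $\tau$ be the largest scale at most $c_0\varepsilon$, for a small constant $c_0$. Let $t$ be the largest scale with $3C_0t\le\tau$ and $\Lambda N(t)\ge n+2d$. Then $N(t)=O(n+E)$. Proposition 14, followed by coarsening, gives $\tau$-tables for $K$ and $K^\circ$ in $O(n+E)$ time. They have size $O(E)$.

**Part (b).** Apply Proposition 11 with $\eta=\eta_1$ to these tables and the nonzero input points, which form a $0$-core. For small $c_0$, the structure returns $p\in P$ with
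$$\langle p,u\rangle\ge(1-\varepsilon)h_K(u)\ge h_K(u)-\varepsilon w_K(u).\tag{16}$$

For membership, (9) gives in constant time a value between $h_{K^\circ}(x)$ and $(1+\varepsilon)h_{K^\circ}(x)$. Answer yes if this value is at most $1+\varepsilon$. Every point of $K$ is accepted, and every accepted point lies in $(1+\varepsilon)K\subseteq K+\varepsilon(K-K)$.

Both guarantees in (b) are affinely invariant, so they hold in the original coordinates.

**Part (a).** If $n\le E$, return $P$. Otherwise, return the $O(E)$ points stored in the extreme-point structure. Adding the first inequality of (16) for $u$ and $-u$ shows that they form an $\varepsilon$-kernel. The time is $O(n+E)=O(n)$.

**Part (c).** Write $L=K_1+K_2$. Linear optimization over $L$ takes $O(n)$ time, so we can normalize $L$ as above.

Build tables for each $K_i$ in its own normalized coordinates, with parameter $c_1\varepsilon$ for a small constant $c_1$. They evaluate $h_{K_i}(u)$ within $c_1\varepsilon w_{K_i}(u)$ in constant time, and this guarantee is affinely invariant. Support functions and widths add under Minkowski sums. We therefore have a constant-time oracle for $h_L$ with error $O(c_1\varepsilon)$ on $\{\|u\|\le3\}$.

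Theorem 7 and (10) give $O(E)$ halfspaces whose intersection lies between $L$ and $(1+\varepsilon)L$. For a representation by points, Corollary 13 and (11) give an $(\varepsilon/2)$-core $I$ of $L$ of size $O(E)$. Then $(1+\varepsilon)\operatorname{conv}I$ lies between the same two bodies. Finally, $(1+\varepsilon)L\subseteq L+\varepsilon(L-L)$.

**Part (d).** We use the standard reductions, as in [5, 6], in the original coordinates.

For the diameter, take $O(E)$ directions such that every direction is within angle $\sqrt\varepsilon$ of one of them. For each such $u$, query the extreme-point structure with $u$ and $-u$. The farthest of the resulting pairs has distance at least $(1-2\varepsilon)\cos\sqrt\varepsilon=1-O(\varepsilon)$ times the diameter.

The minimum width is the radius of the largest origin-centered ball in $L=K-K$. Part (c) gives $O(E)$ halfspaces whose intersection lies between $L$ and $(1+2\varepsilon)L$. The least distance from the origin to their bounding hyperplanes approximates the width within a factor $1+2\varepsilon$.

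Rescaling $\varepsilon$ by a constant completes the proof. ∎

The theorem also improves the $O(n\varepsilon^{-d/4-\alpha})$ bound of [5] for bichromatic closest pair, through the usual grid reduction.

**Corollary 15.** With hashing and unrestricted floor, a $(1+\varepsilon)$-approximate bichromatic closest pair of $n$ points can be found in $O(n\varepsilon^{-d/4})$ expected time.

*Proof.* Compute a $2$-approximation in expected linear time [17]. Unless the optimum is zero, rescale so that it lies in $[1,2]$. Bucket the points in a unit grid. Each cell needs to be paired with only $O(1)$ cells.

Consider a pair of cells holding $k$ points. Brute force takes $O(k^2)$ time. Alternatively, lift each red point $p$ to $(p,\langle p,p\rangle)\in\mathbb R^{d+1}$, and for each blue point $x$ make an extreme-point query in direction $(2x,-1)$. The objective equals $\langle x,x\rangle$ minus the squared distance, so its range has length $O(1)$. By Theorem 1(b), we find the minimum squared distance within $O(\varepsilon)$ in $O(k+\varepsilon^{-d/2})$ time.

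The smaller of the two costs is $O(k\varepsilon^{-d/4})$. Sum over the pairs of cells. ∎
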